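\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Quasidisks and the phase transition of the integral means spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_k$ be the universal integral means spectrum of conformal maps with a $k$-quasiconformal extension. We show that $B_k(t)=k|t|-1$ for complex $t$ if and only if $|t|\ge 2/k$, and that the transition has infinite order in every direction. For $k|t|=2-\eps$, the excess over $k|t|-1$ lies between $(4/e^2)^{(1+o(1))/\eps}$ and $(4/e^2)^{(1-o(1))/(K\eps)}$, where $K=(1+k)/(1-k)$.
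\end{abstract}

\maketitle

\section{Introduction}

For a bounded conformal map $f$ of the unit disk $\DD$ and $t\in\C$, put
\[
\beta_f(t)=\limsup_{r\to1}\frac{\log\int_{|z|=r}|f'(z)^t|\,|dz|}{\log\frac1{1-r}},
\]
where the power is formed with a holomorphic branch of $\log f'$. For $0<k<1$, let $B_k(t)$ be the supremum of $\beta_f(t)$ over the maps that extend to a quasiconformal map of $\C$ with $|\bar\partial f|\le k|\partial f|$. A single boundary singularity of the form $z^\sigma$, with $|\sigma-1|=k$, shows that the \emph{excess}
\[
E_k(t)=B_k(t)-(k|t|-1)
\]
is non-negative.

Prause \cite{prause} proved that $E_k$ vanishes on the arc $|t|=2/k$, $\re t\ge2$. Following Becker and Pommerenke \cite{BP}, he conjectured that it vanishes on the whole circle. We determine the zero set of $E_k$ exactly, and we find the rate at which $E_k$ leaves zero inside the circle. Throughout, $K=(1+k)/(1-k)$.

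\begin{theorem}\label{thm:main}
Let $0<k<1$ and $t\in\C$. Then
\[
B_k(t)=k|t|-1\quad\text{if and only if}\quad |t|\ge\frac2k .
\]
If $k|t|=2-\eps$ and $\eps\downarrow0$, then, uniformly in $\arg t$,
\begin{equation}\label{eq:main}
\Big(\frac4{e^2}\Big)^{\frac{1+o(1)}{\eps}}\le E_k(t)\le\Big(\frac4{e^2}\Big)^{\frac{1-o(1)}{K\eps}} .
\end{equation}
\end{theorem}

Thus $\log(1/E_k)\asymp1/\eps$ for every $k$, and the constant $4/e^2$ is sharp on both sides as $k\to0$. The upper bound holds in a uniform form. Put
\[
\gamma_0=\log(e^2/4)=2-2\log2 .
\]

\begin{theorem}\label{thm:upper}
For every $0<\gamma<\gamma_0$ there is $C_\gamma$ such that
\[
E_k(t)\le C_\gamma\,\eps\,e^{-\gamma/(K\eps)}
\]
for all $0<k<1$ and all $t\in\C$ with $k|t|=2-\eps\in(0,2)$.
\end{theorem}

The proof uses holomorphic motions and Jensen's inequality, as in \cite{AIPS,prause}. Besides an a priori bound for the motion, we use the size of its first variation. This variation is controlled by the hyperbolic derivative $D$ of a self-map of the half-plane. It falls short of the a priori bound by half an average of $(1-D)^2$, and the main step is a sharp lower bound for this average in terms of entropy. The discrepancy $(1-D)^2$ is akin to that in Hedenmalm's zero packing problem \cite{hed2}. The Möbius distortion $1-D$ and its relation to entropy have been studied for inner functions, see \cite{IN}.

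For real $t\ge2$, Prause and Smirnov \cite{PS} proved $B_k(t)\le k^2t^2/4$, which gives $E_k(t)\le\eps^2/4$. Hedenmalm \cite{hed1} proved $B_k(t)\le(1+7k)^2k^2|t|^2/4$ for complex $t$, and Ivrii \cite{ivrii} showed that $k^2|t|^2/4$ is not sharp when $k$ and $k|t|$ are small. Brennan's conjecture was recently proved by OpenAI \cite{openai}. Binder, Ivrii, Prause and Smirnov \cite{BIPS} shortened the proof and bounded the spectrum of all bounded conformal maps by $t^2/4$ for real $t\in[-2,2]$. Our a priori bound requires all complex exponents of modulus $2$, so we extend their method in Section~\ref{se:circle}.

\subsection{The constant in the phase transition}
Linearity of the unrestricted universal spectrum for large exponents is due to Carleson and Makarov \cite{CM} in the negative direction and to Binder \cite{binder} in complex directions. For quasidisks, Theorem~\ref{thm:main} locates the transition and gives its order. One might hope that $E_k(t)^\eps\to4/e^2$ for every $k$ and in every direction. This is false.

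\begin{theorem}\label{thm:notsharp}
Let $|t_0|=2/k$ and $\sigma=1-2/t_0$. If $\re(1+\sigma^{-1}+\sigma^{-2})<0$, then
\[
\liminf_{\eps\downarrow0}E_k\big((1-\eps/2)t_0\big)^{\eps}>\frac4{e^2}.
\]
This applies, for instance, to $k=2/\sqrt5$ and $t_0=2\pm i$.
\end{theorem}

We do not determine the limit of $E_k^\eps$ for any fixed $k>0$, nor do we prove that it exists. We expect that it equals $4/e^2$ for all sufficiently small $k$.

Below, $\HH$ is the upper half-plane and $z=x+iy$.

\section{The critical circle}\label{se:circle}

Let $\Sigma$ be the class of univalent functions $g(\zeta)=\zeta+O(1/\zeta)$ in $|\zeta|>1$, with $\log g'(\infty)=0$. We recall the classical bound
\begin{equation}\label{eq:pointwise}
|\log g'(\zeta)|\le-\log(1-|\zeta|^{-2}).
\end{equation}

\begin{proposition}\label{prop:circle}
As $r\downarrow0$, uniformly for $g\in\Sigma$ and $|t|=2$,
\[
\int_0^{2\pi}|g'(e^{r+i\xi})^t|\,d\xi\le r^{-1-o(1)} .
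\]
\end{proposition}

We follow the signed area method of \cite{openai,BIPS}. For non-real $t$, the potential whose critical points are counted there becomes multivalued. Its branch at a critical point also need not match the branch of $\log g'$. We replace the count by the existence of variational solutions of Hamilton--Jacobi equations, due to Chaperon and Sikorav \cite{chaperon}. See \cite{roos} for the following form.

\begin{theorem}\label{thm:HJ}
Let $\mathcal H(\tau,\xi,p)$ be smooth on $[0,T]\times\R^2\times\R^2$ and bounded together with its derivatives. Let $\eta\colon\R^2\to\R$ be smooth and Lipschitz. There is a continuous function $S$ on $[0,T]\times\R^2$ with the following property. For every $(\tau,\xi)$, some Hamiltonian trajectory $(\xi(\cdot),p(\cdot))$ satisfies $p(0)=\nabla\eta(\xi(0))$, $\xi(\tau)=\xi$ and
\[
S(\tau,\xi)=\eta(\xi(0))+\int_0^\tau(p\cdot\dot\xi-\mathcal H).
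\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
\emph{Step 1: reduction.} By \eqref{eq:pointwise} it suffices to prove the bound $Cr^{-1-b}$ for fixed $t\ne2$ and fixed small $b>0$. Constants $C$ will depend only on $t$ and $b$. Write
\[
t=2-qc=-2c/\bar c,\qquad c=1+i\alpha,\quad \alpha\in\R,\quad q=4/|c|^2,\quad\delta=b/q .
\]
Define $F_0$ on $\C\setminus[-2,2]$ by $F_0(\zeta+1/\zeta)=g(\zeta)$, and let $F(z)=F_0(z+i\varrho)$ with $0<\varrho<1$. We shall prove that
\begin{equation}\label{eq:goal}
\int_{\cR}y^b\,|(F')^t|\,dA\le C,\qquad \cR=[-3,3]\times[0,1].
\end{equation}
Let $\varrho\to0$ and apply this to finitely many rotations of $g$. This bounds the integral of $(|\zeta|-1)^b|(g')^t|$ over a fixed annulus adjacent to the unit circle. Monotonicity of integral means then gives the claim.

By standard distortion estimates, $|F|\le C$ on $\cR$, and $|\log F'|+|F''|\le C$ on the closure of $\HH\setminus\cR$. Also $y|N|\le C$ in $\HH$, where $N=F''/F'$.

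Fix a smooth non-decreasing function $\theta_0$ which equals $\log\tau$ on $(0,1]$ and is constant on $[2,\infty)$. Put $\theta=\delta\theta_0$ and $Y(\tau)=\tau+\tau^2\theta'(\tau)$. For small $b$ we have $Y'>0$ and $\theta\le1/2$. Set
\[
U(z,\tau)=\frac y\tau+\theta(\tau)-1-\re(c\log F'(z)).
\]

\emph{Step 2: a covering property.} We claim that for almost every $(\xi,h)\in F(\HH)\times(1,\infty)$ there are $z\in\HH$ and $\tau>0$ with
\begin{equation}\label{eq:cover}
\xi=F(z)-ic\tau F'(z),\qquad U(z,\tau)=h,\qquad y>Y(\tau).
\end{equation}
Redefine $F$ inside a thin ellipse around its slit, contained in the lower half-plane, so that it becomes a smooth diffeomorphism of $\C$. Let $\eta=\im F^{-1}$, and regard gradients as complex numbers. Let $\ell$ be the continuous logarithm of $-i/\overline{\nabla\eta}$ that vanishes at infinity. Then $\ell\circ F=\log F'$ in $\HH$.

For $p\neq0$ put $w=\xi+\tau c/\bar p$ and $\omega=\overline{\nabla\eta(w)}/\bar p$, and define
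\[
\mathcal H(\tau,\xi,p)=\chi(\omega)\re\big(c(\ell(w)+\log\omega)\big).
\]
Here $\log\omega$ is the principal branch, and $\chi$ is a smooth cutoff supported in $|\omega-1|\le1/2$ and equal to $1$ near $1$. The function $\mathcal H$ vanishes for small and for large $|p|$, and it satisfies the hypotheses of Theorem~\ref{thm:HJ} for every $T$. Near $\{\omega=1\}$ it is locally a branch of $\re(c\log(-i/\bar p))$, a function of $p$ alone. So the trajectory starting at $(w,\nabla\eta(w))$ has constant momentum and position $w-ic\tau e^{\ell(w)}$. The corresponding value of $S$ is $\eta(w)-\tau-\tau\re(c\ell(w))$.

By Sard's theorem, for almost every $\xi$ the set
\[
\Gamma_\xi=\{(w,\tau):\tau>0,\ w-ic\tau e^{\ell(w)}=\xi\}
\]
is a smooth one-dimensional manifold. On it, consider the function $V=\eta/\tau+\theta-1-\re(c\ell)$. Differentiating the constraint gives $d\eta=\re(-ie^{-\ell}dw)=d\tau+\tau\,d\re(c\ell)$. Hence
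\begin{equation}\label{eq:dV}
dV=(Y(\tau)-\eta)\,\tau^{-2}\,d\tau\quad\text{on }\Gamma_\xi.
\end{equation}
As $\tau\to\infty$ on $\Gamma_\xi$, we have $w\to\infty$, $\ell\to0$ and $\eta/\tau\to1$. So we may choose $T$ such that $V<1$ on $\Gamma_\xi\cap\{\tau=T\}$.

Let $\xi\in F(\HH)$, and let $h>1$ be a regular value of $V$. The continuous function $S(\tau,\xi)/\tau+\theta(\tau)$ tends to $+\infty$ as $\tau\to0$, since $\eta(\xi)>0$. For each $\tau$ it equals $V(w,\tau)$ at some point of $\Gamma_\xi$. Let $\tau_0$ be the first time at which it equals $h$. There are points $(w_n,\tau_n)\to(w_0,\tau_0)$ of $\Gamma_\xi$ with $\tau_n<\tau_0$ and $V(w_n,\tau_n)>h=V(w_0,\tau_0)$. Since $h$ is regular, \eqref{eq:dV} shows that $\tau$ is a local parameter there and that $\eta(w_0)>Y(\tau_0)$. This proves \eqref{eq:cover} with $z=F^{-1}(w_0)$.

\emph{Step 3: the signed area inequality.} Let $\tau_*=Y^{-1}(y)$, and put
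\[
u(z)=U(z,\tau_*),\qquad G(z)=F(z)-ic\tau_*F'(z).
\]
There is $h_0\ge 4|c|$, depending only on $t$ and $b$, such that $u\le h_0$ outside $\cR$. Fix $h>h_0$. On $(0,\tau_*]$ the function $U(z,\cdot)$ decreases from $+\infty$ to $u(z)$, with non-zero derivative. If $u(z)\le h$, let $\tau(z)\le\tau_*$ be the solution of $U(z,\tau)=h$. Otherwise let $\tau(z)=\tau_*$.

The map $G_h=F-ic\tau F'$ is locally Lipschitz in $\HH$ and has boundary values $F$ on $\R$. For large $z$ we have $\tau\le y/h$, so $|G_h-F|\le|z|/2$. Hence $G_h$ has the same degree as $F|_\HH$, namely $1$ on $F(\HH)$ and $0$ off its closure.

In $\{u<h\}$ put $Z=y/\tau-\tau\theta'(\tau)>1$. Implicit differentiation gives $\tau_z=(1-ic\tau N)/(2iZ)$, and therefore
\[
J_{G_h}=|F'|^2\,|1-ic\tau N|^2\,(1-1/Z)\ge0 .
\]
For almost every $h$, the set $\{u=h\}$ has area zero, and by Step 2 almost every point of $F(\HH)$ has a preimage in $\{u<h\}$. For such $h$, the signed number of preimages in $\{u>h\}$ is non-positive for almost every point of $\C$. On that set $G_h=G$, so the area formula gives $\int_{\{u>h\}}J_G\,dA\le0$. Integrate this against $qe^{qh}\,dh$ over $h>h_0$. Since $|J_G|\le C|F'|^2$ on $\cR$, we obtain
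\begin{equation}\label{eq:signed}
\int_\cR e^{qu}J_G\,dA\le e^{qh_0}\int_\cR|J_G|\,dA\le C .
\end{equation}

\emph{Step 4: integration by parts.} Put $\kappa=1+\delta$ and $W=|(F')^t|$. On $\cR$ we have $\tau_*=y/\kappa$. So $e^{qu}|F'|^2$ is a positive constant multiple of $y^bW$, and
\[
\kappa^2J_G/|F'|^2=\kappa\delta-2\delta y\re(icN)-y\re(ic^2N)+|c|^2y^2|N|^2 .
\]
Using $W_x=W\re(tN)$, $W_y=W\re(itN)$ and $\Delta W=4|N|^2W$, we find
\[
q\kappa^2y^bW\frac{J_G}{|F'|^2}=b\kappa\,y^bW+b\alpha\,y^{b+1}W_x+\operatorname{div}(y^{b+2}\nabla W).
\]
The last two terms integrate to boundary terms. These vanish on $y=0$ and are at most $C$ in absolute value on the rest of $\partial\cR$. Thus \eqref{eq:signed} implies \eqref{eq:goal}.
\end{proof}

\section{Averages of the hyperbolic derivative}\label{se:local}

For a holomorphic map $H\colon\HH\to\HH$ write
\[
v=\im H,\qquad Q=\frac{yH'}{v},\qquad D=|Q|\le1,\qquad M=1-D^2 .
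\]
In this section gradients, Laplacians and convolutions refer to the hyperbolic metric $|dz|/y$.

Normalise $z=H(z)=i$ by real affine maps and conjugate by $(z-i)/(z+i)$. The resulting self-map of $\DD$ is $Q\zeta+c_2\zeta^2+\cdots$, where $c_2=Q-Q^2+iH''(i)$. Schur's inequality $|c_2|\le M$ therefore reads
\begin{equation}\label{eq:schur}
|y\partial_yQ-iQ\im Q|\le M .
\end{equation}
By Möbius invariance this gives $|\nabla D|\le M$, which is the Schwarz--Pick lemma for derivatives \cite{beardon}. In particular, $|\nabla M|\le 2M$. Equality holds for the map $\zeta^2$ of the disk. For that map $D=\tanh\rho$, where $\rho$ is the distance to the origin. We show that it also minimises a certain average of $(1-D)^2$.

Consider the radial probability kernels $\cK_n=\frac{2n-1}{2\pi}\sech^{2n}\rho$, and put
\[
\Lambda(m)=\int_0^\infty\frac{e^{-2s}\tanh s}{(1+m\sinh^2s)^{3/2}}\,ds,\qquad0\le m\le1 .
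\]
This function is positive, continuous and decreasing. Direct integration gives $\Lambda(0)=\log2-\frac12$ and
\[
\int_{-1}^1\Lambda(1-a^2)\,da=2\int_0^\infty e^{-2s}\tanh s\,\sech^2s\,ds=3-4\log2 .
\]
Consequently
\begin{equation}\label{eq:gamma0}
2\Lambda(0)+\int_{-1}^1\Lambda(1-a^2)\,da=\gamma_0 .
\end{equation}

\begin{lemma}\label{lem:local}
At every point of $\HH$ we have $\cK_1*(1-D)^2\ge M\Lambda(M)$.
\end{lemma}

\begin{proof}
Consider first the model $\zeta^2$. Take a point at distance $\rho$ from the origin, and average $\sech^2$ of its distance to the points of the circle of radius $s$ about the origin. By the law of cosines, the result is
\[
\cosh\rho\cosh s\,(\cosh^2\rho+\sinh^2s)^{-3/2}.
\]
Integrating against $(1-\tanh s)^2\sinh s\,ds$ shows that equality holds for the model.

In general we may assume that $H$ is neither constant nor an automorphism. Put $\phi=-\log D$, so that $M=1-e^{-2\phi}$, and put $A=4\sinh^2\phi$. Away from the zeros of $H'$ we have $\Delta\phi=M$ and $|\nabla\phi|^2\le A$. For concave $\psi$, therefore,
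\begin{equation}\label{eq:compare}
\Delta(\psi\circ\phi)\ge(\mathcal L\psi)\circ\phi,\qquad \mathcal L\psi=A\psi''+M\psi' .
\end{equation}
In the model equality holds for all $\psi$. Thus $\mathcal L$ is the radial Laplacian in the variable $\phi=\log\coth\rho$.

Let $\kappa_n=2n(2n-1)$. Define radial functions by
\[
g_1=(1-\tanh\rho)^2,\qquad g_{n+1}=(1-\Delta/\kappa_n)^{-1}g_n .
\]
The resolvent is a convolution with a radially decreasing probability kernel. So each $g_n$ takes values in $[0,1]$, decreases to $0$ as $\rho\to\infty$, and is smooth for $\rho>0$. For $n\ge2$ it is $C^1$ at the origin. We claim that $g_n$ is a concave function of $\phi$ for $n\ge2$.

Write $g_1=\sum_{n\ge2}a_nM^n$, where $a_n=2|\binom{1/2}n|$. We have
\begin{equation}\label{eq:powers}
\mathcal LM^j=2j(2j-1)M^j-2j(2j+1)M^{j+1},
\end{equation}
and hence $(1-\mathcal L/2)\sum_{j=1}^mM^j/(2j+1)=mM^{m+1}$. It follows that $g_2=\sum_{j\ge1}b_jM^j$, where $b_j=T_j/(2j+1)$ and $T_j=\sum_{m\ge j}a_{m+1}/m$. Since $T_{j+1}\le\sum_{n>j+1}a_n=(2j+1)a_{j+1}$,
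\[
e_j:=jb_j-(j+1)b_{j+1}=\frac{(2j+3)a_{j+1}-T_{j+1}}{(2j+1)(2j+3)}\ge0 .
\]
So $dg_2/d\phi=2(b_1-\sum_je_jM^j)$ is decreasing, and $g_2$ is concave.

Suppose now that $g_n$ is concave. Put $\psi=g_{n+1}$ and
\[
u=A\psi''=\kappa_n(\psi-g_n)-M\psi'.
\]
We have $\psi'\ge0$ and $\psi\le\max g_n$, so $\limsup u\le0$ at both ends of $(0,\infty)$. Differentiating twice gives
\[
u''+\frac MAu'-\frac{\kappa_n+2M}Au=-\kappa_ng_n''-M''\psi'\ge0 .
\]
Thus $u$ has no positive maximum, and the claim follows.

By \eqref{eq:compare}, $(1-\Delta/\kappa_n)(g_{n+1}\circ\phi)\le g_n\circ\phi$. This holds in the sense of distributions on all of $\HH$, because $g_{n+1}\circ\phi$ is locally Lipschitz and the zeros of $H'$ are isolated. By \eqref{eq:powers}, $(1-\Delta/\kappa_n)\cK_n=\cK_{n+1}$. The kernels and their derivatives are integrable, so
\[
\cK_{n+1}*(g_{n+1}\circ\phi)\le\cK_n*(g_n\circ\phi),
\]
with equality in the model. The $g_n$ are locally equicontinuous on $(0,\infty)$ by concavity, and $\cK_n$ is an approximate identity. In the model this shows that $g_n\to M\Lambda(M)$. For general $H$ it then proves the lemma where $H'\ne0$, and hence everywhere by continuity.
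\end{proof}

\section{An entropy inequality}\label{se:entropy}

Let $\nu$ be a $2\pi$-periodic positive measure on $\R$ with mass one per period. We apply the previous section to $H(z)=\frac12\int_{[0,2\pi)}\cot\frac{\xi-z}2\,d\nu(\xi)$, for which
\[
v(z)=\int_\R\frac{y\,d\nu(\xi)}{|z-\xi|^2},\qquad H'(z)=\int_\R\frac{d\nu(\xi)}{(z-\xi)^2}.
\]
For large $L$ and $r=e^{-L}$, consider two averages of total mass one:
\[
\EE[g]=\frac1{\pi L}\int_r^1\!\!\int_0^{2\pi}g\,v\,dx\,\frac{dy}y,\qquad
\langle g\rangle=\frac1L\int_{[0,2\pi)}\int_{-L}^0g(\xi+ie^s)\,ds\,d\nu(\xi).
\]
Put
\[
d=\EE[M],\qquad\cD=\EE[(1-D)^2],\qquad a=\re Q=y\partial_y\log v .
\]

The number $d$ is the entropy dimension of $\nu$ at scale $r$. Indeed, let $h(y)=\frac1\pi\int_0^{2\pi}v\log v\,dx$. Then $y^2h''(y)=\frac1\pi\int_0^{2\pi}D^2v\,dx\le1$, and so $|yh'|\le1$. Integrating $yh''$ over $(r,1)$ gives
\begin{equation}\label{eq:entropy}
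h(r)=(1-d)L+O(1).
\end{equation}
By Harnack's inequality, the Poisson average of $\log v(\cdot+ir)$ at scale $r$ about $\xi$ equals $\log v(\xi+ir)+O(1)$. Integrating in $\nu$ gives $h(r)=-L\langle a\rangle+O(1)$. Hence
\begin{equation}\label{eq:dim}
d=\langle1+a\rangle+O(1/L).
\end{equation}

\begin{proposition}\label{prop:entropy}
For $0<\gamma<\gamma_0$ there is $C=C(\gamma)$ such that, for every $T\ge1$,
\[
d\le\Big(\frac{2T}\gamma+C\Big)\cD+Ce^{-T}+O(1/L).
\]
The implied constant depends only on $\gamma$ and $T$.
\end{proposition}

\begin{proof}
We omit the terms $O(1/L)$ throughout.

\emph{Step 1: passing to vertical lines.} The kernel $\cK_1(z,\xi+ie^s)$ has integral $y^2/(\pi|z-\xi|^2)$ over $s\in\R$. Its mass beyond distance $\rho$ is $\sech\rho$. Lemma~\ref{lem:local}, Fubini's theorem and periodicity therefore give
\begin{equation}\label{eq:lines}
\langle M\Lambda(M)\rangle\le\cD .
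\end{equation}
Let a dot denote $d/ds$ along the line $\xi+ie^s$. By \eqref{eq:schur},
\[
|\dot a|\le1,\qquad\dot a\le M-(\im Q)^2=2M-(1-a^2).
\]
Hence $\langle1-a^2\rangle\le2\langle M\rangle\le C\cD$. As $1+a\le2a^++1-a^2$, \eqref{eq:dim} yields
\begin{equation}\label{eq:aplus}
d\le2\langle a^+\rangle+C\cD .
\end{equation}

\emph{Step 2: the cost of a sign change.} Fix $\gamma_1\in(\gamma,\gamma_0)$. Take a small $\eta>0$, then $S\ge1$ with $\tanh S>1-\eta$, and then a small $\eta'>0$. Call $s\in(-L+S,-S)$ \emph{regular} for $\xi$ if $a=0$ and $M\le\eta'$ at $\xi+ie^s$. Let $n(\xi)$ be the number of regular values, and let $\mathcal N=L^{-1}\int_{[0,2\pi)}n\,d\nu$. We claim that
\begin{equation}\label{eq:cost}
\gamma_1\mathcal N\le\cD .
\end{equation}

At a regular point, use real affine maps in the domain and in the range to arrange that $\xi=0$, $s=0$ and $H(i)=i$. As $\eta'\to0$, normality shows that $H$ is locally uniformly close to one of the maps $2/(\pm1-z)\mp1$. Its representing measure is then vaguely close to $2\delta_{\pm1}$. For these two maps, $a(ie^s)=-\tanh s$. So, for small $\eta'$, regular values on the same line are more than $2S$ apart. Between two of them, $a$ rises from below $-1+\eta$ to above $1-\eta$. Since $\dot a\le M\le1-a^2$ and $\Lambda$ decreases, we have $M\Lambda(M)\ge\Lambda(1-a^2)\,\dot a^+$. Therefore
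\begin{equation}\label{eq:cost1}
\langle M\Lambda(M)\mathbf 1_{\{a\ge-1+\eta\}}\rangle\ge\mathcal N\int_{-1+\eta}^{1-\eta}\Lambda(1-a^2)\,da .
\end{equation}

A regular point also contributes to the lines near the point mass. Put $Q_\xi(z)=(\bar z-\xi)/(z-\xi)$. Then $Q(z)$ is the mean of the unimodular numbers $Q_\xi(z)$ under the probability measure $y\,d\nu(\xi)/(v(z)|z-\xi|^2)$, and $M(z)$ is their variance. Writing $z=\xi'+iy$ and using periodicity, we get
\[
L\langle M\mathbf 1_{\{a<-1+\eta\}}\rangle=\int_{[0,2\pi)}\!d\nu(\xi)\int_\R\int_r^1\frac{|Q_\xi(z)-Q(z)|^2}{v(z)|z-\xi|^2}\mathbf 1_{\{a(z)<-1+\eta\}}\,dy\,d\nu(\xi').
\]
Fix $\xi$ and a regular value, and normalise as above. The form of the inner double integral is unchanged. Restrict it to $\frac12<|\xi'|<2$ and $e^{-S}<y<e^S$. These regions are disjoint for different regular values. In the limit $\eta'\to0$ we have $Q=-1$, $v=2/y$ and $|Q_0+1|^2=4/(1+y^2)$ above the point mass. So the lower limit of the restricted integral is at least
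\[
\int_{e^{-S}}^{e^S}\frac{4y\,dy}{(1+y^2)^2}=2\tanh S>2(1-\eta).
\]
Since $M\le2\eta$ when $a<-1+\eta$, for small $\eta'$ we obtain
\begin{equation}\label{eq:cost2}
\langle M\Lambda(M)\mathbf 1_{\{a<-1+\eta\}}\rangle\ge2(1-\eta)\Lambda(2\eta)\,\mathcal N .
\end{equation}
Add \eqref{eq:cost1} and \eqref{eq:cost2}. For small $\eta$, \eqref{eq:gamma0} and \eqref{eq:lines} now give \eqref{eq:cost}. From here on, $\eta$, $S$ and $\eta'$ are fixed in terms of $\gamma$.

\emph{Step 3: long excursions are rare.} An \emph{excursion} of $\xi$ is a component $I$ of $\{s\in(-L,0):a(\xi+ie^s)>0\}$. Its weight is $w_I=\int_Ia\,ds$. By the \emph{rate} of a class of excursions we mean $L^{-1}$ times the $\nu$-average of their number.

For each integer $0\le m<L$, divide $[0,2\pi)$ into intervals $J$ of length comparable to $e^{-m}$. Let $v_J$ be the maximum of $v$ on the box $J\times[e^{-m-1},e^{-m}]$. Suppose that $\xi\in J$ has an excursion of weight at least $w\ge1$, with upper endpoint in $(-m-1,-m]$. There is at most one such excursion. At its lower endpoint $\xi+iy'$ we have $v\le e^{-w}v_J$, and so
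\[
\nu([\xi-y',\xi+y'])\le2y'e^{-w}v_J .
\]
Cover the set of these $\xi$ by such intervals with bounded overlap. Its $\nu$-measure is then seen to be at most $Ce^{-w}v_J|J|$. By Harnack's inequality, $\sum_Jv_J|J|\le C$. So excursions of weight at least $w$ have rate at most $Ce^{-w}$.

If $M>\eta'$ somewhere in a box, then $(1-D)^2\ge\eta'^2/C$ on the whole box. Sum the same estimate over these boxes only. It follows that excursions of weight at least $w$ whose upper endpoint is not regular have rate at most $C\eta'^{-2}e^{-w}\cD$. Endpoints within $S$ of $-L$ or $0$ contribute only $O(1/L)$. Fix $w_0\ge1$ with $C\eta'^{-2}e^{-w_0}\le1/\gamma-1/\gamma_1$. By \eqref{eq:cost}, excursions of weight at least $w_0$ have rate at most $\cD/\gamma$.

\emph{Step 4: conclusion.} For every excursion,
\[
w_I\le w_I\mathbf 1_{\{w_I<w_0\}}+T\,\mathbf 1_{\{w_I\ge w_0\}}+(w_I-T)^+ .
\]
If $I=(-L,0)$, the first term contributes $O(1/L)$. Otherwise it is at most $3w_0\int_I(1-a^2)\,ds$. Indeed, either $a\le\frac12$ on $I$, or $|\dot a|\le1$ forces $\int_I(1-a^2)\,ds\ge\frac38$. Summing and averaging gives
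\[
\langle a^+\rangle\le Cw_0\cD+\frac T\gamma\cD+C\int_T^\infty e^{-w}\,dw .
\]
Together with \eqref{eq:aplus}, this proves the proposition.
\end{proof}

\section{Proof of the upper bounds}\label{se:upper}

We prove Theorem~\ref{thm:upper}, and also that $E_k(t)=0$ for $k|t|\ge2$.

Normalise $f$ by $f(0)=0$ and $f'(0)=1$. Since $f$ has a quasiconformal extension, $\log(f(z)/z)$ is bounded \cite[Lemma 5.2]{prause}. So we may replace $f$ by $g(\zeta)=1/f(1/\zeta)+\mathrm{const}\in\Sigma$. The Beltrami coefficient of $g$ is $k\mu$, with $|\mu|\le\mathbf 1_\DD$. For $\lambda\in\DD$, let $g_\lambda\in\Sigma$ be the principal solution with coefficient $\lambda\mu$, see \cite{AIM}.

Let $p=k|t|=2-\eps\in(0,2]$ and $r=e^{-L}$. Put
\[
I=\int_0^{2\pi}|g'(e^{r+i\xi})^t|\,d\xi,\qquad\wp(\xi)=\frac{|g'(e^{r+i\xi})^t|}I,\qquad\mathcal E=\int_0^{2\pi}\wp\log\wp\,d\xi .
\]
We use the notation of Section~\ref{se:entropy} with $d\nu=\wp\,d\xi$. Jensen's inequality and \eqref{eq:entropy} give
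\begin{equation}\label{eq:Elower}
\mathcal E\ge(1-d)L-O(1).
\end{equation}
The function
\[
\Phi(\lambda)=\int_0^{2\pi}\log g_\lambda'(e^{r+i\xi})\,d\nu(\xi)
\]
is holomorphic in $\DD$ and vanishes at $0$. Moreover, $\log I=\re(t\Phi(k))-\mathcal E$. By Jensen's inequality and Proposition~\ref{prop:circle}, we have $\re(\tau\Phi(\lambda))-\mathcal E\le L+o(L)$ uniformly for $|\tau|=2$ and $\lambda\in\DD$. Thus
\[
|\Phi|\le\mathcal M:=\tfrac12(L+\mathcal E)+o(L).
\]
The Schwarz--Pick lemma, applied to $\Phi(\lambda)/(\lambda\mathcal M)$, yields
\begin{equation}\label{eq:SP}
|\Phi(k)|\le k\Big(\Big(1-\frac1K\Big)\mathcal M+\frac{|\Phi'(0)|}K\Big).
\end{equation}

The derivative of $\log g_\lambda'(\zeta)$ at $\lambda=0$ is $-\frac1\pi\int_\DD\mu(w)(w-\zeta)^{-2}\,dA(w)$. Split the kernel as
\[
\frac1{(w-\zeta)^2}=\frac\zeta{w(w-\zeta)^2}+\frac1{w(w-\zeta)} .
\]
The last term has bounded norm in $L^1(\DD)$. For $\zeta=e^{r+i\xi}$ and $w=e^{r+iz}$ we have $w\zeta/(w-\zeta)^2=-1/(4\sin^2\frac{z-\xi}2)$. Therefore
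\[
|\Phi'(0)|\le\frac1\pi\int_r^\infty\!\!\int_0^{2\pi}|H'|\,dx\,dy+O(1)=L\,\EE[D]+O(1).
\]
Since $2D=2-M-(1-D)^2$, we have $\EE[D]=1-d/2-\cD/2$.

Insert this in \eqref{eq:SP}. In the resulting bound for $\log I$, the coefficient of $\mathcal E$ is $\frac p2(1-\frac1K)-1<0$. So \eqref{eq:Elower} gives
\begin{equation}\label{eq:final}
\frac{\log I}L\le p-1+\frac\eps2\,d-\frac p{2K}\,\cD+o(1).
\end{equation}
For $\eps=0$ this says that $B_k(t)\le1$. By \eqref{eq:pointwise} and the Schwarz lemma, $|\log g'(e^{r+i\xi})|\le kL+O(1)$. It follows that $E_k(t)=0$ whenever $k|t|\ge2$.

For $\eps>0$, take $C$ from Proposition~\ref{prop:entropy} and define $T$ by $\eps(2T/\gamma+C)=p/K$. Then $T\ge\gamma/(K\eps)-C'$, where $C'$ depends only on $\gamma$. If $T\ge1$, the proposition and \eqref{eq:final} give $E_k(t)\le C\eps e^{-T}/2$. If $T<1$, then $d\le1$ gives $E_k(t)\le\eps/2\le\eps e^{1-T}$. This proves Theorem~\ref{thm:upper}. \qed

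\section{Example: a comb of spirals}\label{se:example}

We now prove the lower bounds. The idea of iterating a map with several extremal tips is due to Carleson and Makarov \cite{CM}. Our building block is an explicit Teichmüller-type deformation with a periodic row of tips.

Let $|\lambda|\le k$ and $\sigma=1+\lambda$. Define $A(z)=z$ and $P(z)=z^\sigma$ in $\overline\HH$. In the lower half-plane, define $A(z)=(z+\lambda\bar z)/\sigma$ and $P(z)=z\bar z^\lambda$. Both maps are $|\lambda|$-quasiconformal. We say that a map has a \emph{tip} at $x\in\R$ with \emph{coefficient} $\Theta'(0)$ if near $x$ it has the form $\Theta\circ P\circ\zeta$. Here $\Theta$ and $\zeta$ are conformal, $\zeta$ is real on $\R$, $\zeta(x)=0$ and $\zeta'(x)=1$.

All the quasiconformal maps constructed below depend continuously on $\lambda$ and reduce to the identity at $\lambda=0$. Logarithms of their coefficients and difference quotients are determined by continuity from $\lambda=0$. All estimates are uniform for $|\lambda|\le k$.

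\subsection{The periodic comb}
For $\re s>0$ put
\[
q_s(z)=1+\frac{s^2}{\sin^2z},\qquad h(s)=\int_0^s\arctan u\,du,\qquad\rho(s)=\frac{2s\,e^{-(\arctan s)/s}}{\sqrt{1+s^2}} .
\]
Fix $s>0$. Let $F$ be the quasiconformal map fixing $0$ and $\pi$ whose Beltrami coefficient is $0$ in $\HH$ and $\lambda\overline{q_s}/|q_s|$ in the lower half-plane. Then $F(z+\pi)=F(z)+\pi$.

\begin{lemma}\label{lem:comb}
There are constants $c_\pm$ such that $F-A-c_\pm$ and its derivatives decay exponentially as $y\to\pm\infty$. The map $F$ has a tip at $0$, with coefficient $c_0$ say. Moreover,
\[
c_+-c_-=2i\Big(\frac{h(s)}\sigma-h\Big(\frac s\sigma\Big)\Big),\qquad\log c_0=\log\rho\Big(\frac s\sigma\Big)-\sigma\log\rho(s)-\frac{i\pi\lambda}2 .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a local primitive of $\sqrt{q_s}$. Note that $q_s>0$ on $\R\setminus\pi\mathbb Z$. Consider the form equal to $d\varphi$ in $\HH$ and to $(d\varphi+\lambda\,d\bar\varphi)/\sigma$ in the lower half-plane. It is defined up to sign, and locally it is the differential of a solution of our Beltrami equation. So $F$ carries its square to a $\pi$-periodic quadratic differential $q(w)\,dw^2$. This is holomorphic and non-zero away from the images of the poles and zeros of $q_s$. Modulo $\pi$, the zeros are $\pm iy_0$, where $\sinh y_0=s$.

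Near $0$, write $\varphi=s\log\zeta$ with $\zeta(z)=z+O(z^3)$ real on $\R$. Then $P\circ\zeta$ is a homeomorphic local solution. So $F$ has a tip at $0$, and $q(w)\sim(s/\sigma)^2w^{-2}$. Near $\pm i\infty$, take $\varphi=z+O(e^{-2|y|})$. Then $e^{\pm2iF}$ is a conformal function of $e^{\pm2iA\circ\varphi}$ near the origin. This gives the exponential decay and shows that $q\to1$ at both ends.

The function $q$ has a simple zero at $F(iy_0)$. It is integrable near $F(-iy_0)$, so it has at most a simple pole there. A count of degrees on the cylinder shows that this point is in fact a simple zero. Now $q-q_{s/\sigma}$ has at most one simple pole per period and vanishes at both ends. Hence $q=q_{s/\sigma}$.

Differentiating in $s$ and substituting $u=\coth y'$, one checks that
\begin{align*}
\int_{y_0}^y\sqrt{1-s^2/\sinh^2y'}\,dy'&=y+k_0(s)+o(1),&&y\to\infty,\\
\int_y^{y_0}\sqrt{s^2/\sinh^2y'-1}\,dy'&=s\log(\rho(s)/y)+o(1),&&y\to0,
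\end{align*}
where $k_0(s)=h(s)-\pi s/2$. As $\lambda$ varies, the images under $F$ of the corresponding segments of the imaginary axis move isotopically and avoid the other singularities. So the integrals of $\sqrt{q_{s/\sigma}}$ along them are given by the analytic continuations of these formulas.

We compare them with the integrals of our form. Below $-iy_0$ the form is $\kappa\,d\varphi$ on the imaginary axis, where $\kappa=(1-\lambda)/\sigma=2/\sigma-1$. We find
\[
c_+=i\big(k_0(s)-k_0(s/\sigma)\big),\qquad c_-=i\big(k_0(s/\sigma)-\kappa k_0(s)\big),
\]
and $F(iy)\sim i\rho(s/\sigma)(y/\rho(s))^\sigma$ as $y\downarrow0$. The stated formulas follow.
\end{proof}

For $\lambda\ne0$, define $\mathsf b>0$ and $\mathsf l\in\R$ by
\[
\log\mathsf b=\re\frac{\sigma\log\rho(s)-\log(\sigma\rho(s/\sigma))}\lambda,\qquad\mathsf l=\re\frac{\sigma h(s)-\sigma^2h(s/\sigma)}\lambda .
\]
Put $\chi=\re(1+\sigma^{-1}+\sigma^{-2})$. We have $\log\rho(s)=\log(2s/e)-s^2/6+O(s^4)$ and $h(s)=s^2/2-s^4/12+O(s^6)$. So $\mathsf l>0$ for small $s$, and
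\begin{equation}\label{eq:Gamma}
\Gamma:=\frac{\mathsf b^2}{2\mathsf l}=\frac4{e^2}\Big(1-\frac{\chi s^2}6+O(s^4)\Big).
\end{equation}

\subsection{Wrapping the comb around a spiral}
Fix such an $s$, and let $R$ be large. Use a cutoff in $R/4<|y|<R/2$ to change $F$ into a periodic map $F_1$ equal to $A+c_\pm$ for $\pm y\ge R/2$. This changes the Beltrami coefficient by $O(e^{-cR})$. We have $F_1(x+iR)-F_1(x-iR)=2iR'$, where
\[
R'=\frac{R+h(s)}\sigma-h\Big(\frac s\sigma\Big).
\]
So the formula $W_0(e^{\pi z/R})=\exp(\pi F_1(z)/R')$, for $|y|\le R$, defines a quasiconformal map of $\C$. It has tips at the points $x_j=e^{-j\pi^2/R}$. As $R\to\infty$ it tends to $P$, and its Beltrami coefficient tends to that of $P$ almost everywhere.

Let $W$ have the Beltrami coefficient of $W_0$ in $\DD$ and that of $P$ outside. Normalise it by $W(0)=0$ and $W/P\to1$ at infinity. Then $W\to P$ as $R\to\infty$. Hence the conformal map $W\circ W_0^{-1}$ tends to the identity locally uniformly in $P(\DD)$. Consider the indices $R\le j\le R^2\log R$. For these, $W$ has a tip at $x_j$ whose coefficient $b_j$ satisfies, uniformly in $j$,
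\[
\log b_j=\log c_0+\log\sigma+\lambda\log\frac R\pi+j\pi^2\Big(\frac\sigma R-\frac1{R'}\Big)+o(1).
\]

Now let $k|t|=2-\eps$ and $R=\omega^{-1/\eps}$, with $0<\omega<1$ fixed and $\eps\to0$. Choose $\lambda$ with $|\lambda|=k-R^{-3}$ and $p:=-\lambda t>0$. Thus $p=k|t|-O(R^{-3})$. By Lemma~\ref{lem:comb},
\[
|b_j^t|=(1+o(1))\Big(\frac{\pi\mathsf b}R\Big)^p\exp\Big(-\frac{pj\pi^2(\mathsf l+o(1))}{R^2}\Big).
\]
Summing over our range of indices gives
\begin{equation}\label{eq:sum}
Z:=\sum_j|b_j^t|=(1+o(1))R^\eps\,\Gamma=(1+o(1))\frac\Gamma\omega .
\end{equation}

\subsection{Iteration}
Put $r=\exp(-R\log^2R)$. At each of our tips, the conformal maps $\Theta$ and $\zeta$ are defined on disks of radius at least $e^{-CR\log R}$. Near infinity, $W$ is a conformal function of $P$. Modify $W$ by cutoffs in the annuli $r<|z-x_j|<2r$ and $1/(2r)<|z|<1/r$. We obtain a map $W_1$ with
\[
W_1(z)=W(x_j)+b_jP(z-x_j)\quad(|z-x_j|\le r),\qquad W_1=P\quad(|z|\ge1/r).
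\]
By Koebe's distortion theorem, this changes the Beltrami coefficient by at most $e^{CR\log R}r^{1-k}$. So $|\mu_{W_1}|\le\eta$ in $\HH$ and $|\mu_{W_1}|\le|\lambda|+\eta$ elsewhere, with $\eta=O(e^{-cR})$.

Let $\phi_j(z)=x_j+r^2z$. Insert rescaled copies of $W_1$ into the disks $|z-x_j|\le r$, and repeat. In the limit we obtain a quasiconformal map $f$ with the same dilatation bounds, such that
\[
f(\phi_j(z))=W(x_j)+b_jr^{2\sigma}f(z),\qquad|z|\le1/r .
\]
For fixed $n$, the intervals $I=\phi_{j_1}\circ\dots\circ\phi_{j_n}([0,1])$ are disjoint and have length $r^{2n}$. The difference quotient $[f]_I$ of $f$ over $I$ equals $(f(1)-f(0))\prod_m(b_{j_m}r^{2\lambda})$. Therefore, as $n\to\infty$,
\begin{equation}\label{eq:partition}
\sum_I|I|\,\big|[f]_I^t\big|\asymp(r^{2n})^{-(p-1+\vartheta)},\qquad\vartheta=\frac{\log Z}{2R\log^2R}.
\end{equation}

It remains to restore conformality in $\HH$. Let $\psi$ be the quasiconformal map which fixes $0$ and $1$, is symmetric about $\R$, and has the Beltrami coefficient of $f$ in $\HH$. Then $\tilde f=f\circ\psi^{-1}$ is conformal in $\HH$. It is $k$-quasiconformal, since $|\lambda|+2\eta\le k$. By Hölder continuity of $\psi$ and $\psi^{-1}$,
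\[
\log|\psi(I)|=(1+O(\eta))\log|I|+O(1).
\]
By compactness of normalised $k$-quasiconformal maps, on the Whitney square above $\psi(I)$ we have
\[
\log\tilde f'=\log[\tilde f]_{\psi(I)}+O(1)=\log[f]_I+\log\frac{|I|}{|\psi(I)|}+O(1).
\]
Thus \eqref{eq:partition} shows that $\int y^{\beta-1}|(\tilde f')^t|\,dA$ diverges over a bounded part of $\HH$ whenever $0<\beta<p-1+\vartheta-C\eta$. Composing with Möbius maps on both sides turns $\tilde f$ into a bounded conformal map of $\DD$ with a $k$-quasiconformal extension to $\C$. We conclude that
\begin{equation}\label{eq:lower}
E_k(t)\ge\frac{\log Z}{2R\log^2R}-O(R^{-3}).
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:notsharp}]
Suppose that $\Gamma/\omega$ stays above a constant greater than $1$. Then \eqref{eq:sum} and \eqref{eq:lower} give $\liminf E_k(t)^\eps\ge\omega$. By \eqref{eq:Gamma}, we can arrange this for every $\omega<4/e^2$ by taking $s$ small, uniformly in $\arg t$. This proves the lower bound in \eqref{eq:main}.

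If $t\to t_0$, then $\lambda\to-2/t_0$. When $\chi<0$ at this value, \eqref{eq:Gamma} allows some $\omega>4/e^2$, which proves Theorem~\ref{thm:notsharp}. In the stated example, $1/\sigma=1\mp2i$ and $\chi=-1$.

Section~\ref{se:upper} gives the upper bound in \eqref{eq:main} and the vanishing of $E_k$ for $|t|\ge2/k$. On each ray from the origin, $E_k$ is convex by Hölder's inequality. It vanishes at $|t|=2/k$ and is positive just before that point. Hence it is positive for all $|t|<2/k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{AIPS} K. Astala, T. Iwaniec, I. Prause and E. Saksman, \emph{Bilipschitz and quasiconformal rotation, stretching and multifractal spectra}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{121} (2015).

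\bibitem{beardon} A. F. Beardon, \emph{The Schwarz--Pick lemma for derivatives}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem{BP} J. Becker and Ch. Pommerenke, \emph{On the Hausdorff dimension of quasicircles}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{12} (1987).

\bibitem{binder} I. Binder, \emph{Phase transition for the universal bounds on the integral means spectrum}, Nonlinearity \textbf{22} (2009).

\bibitem{BIPS} I. Binder, O. Ivrii, I. Prause and S. Smirnov, \emph{Brennan's conjecture and the universal integral means spectrum}, arXiv:2610.23853.

\bibitem{CM} L. Carleson and N. G. Makarov, \emph{Some results connected with Brennan's conjecture}, Ark. Mat. \textbf{32} (1994).

\bibitem{chaperon} M. Chaperon, \emph{Lois de conservation et g\'eom\'etrie symplectique}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{312} (1991).

\bibitem{hed1} H. Hedenmalm, \emph{Bloch functions and asymptotic tail variance}, Adv. Math. \textbf{313} (2017).

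\bibitem{hed2} H. Hedenmalm, \emph{Bloch functions, asymptotic variance, and geometric zero packing}, Amer. J. Math. \textbf{142} (2020).

\bibitem{ivrii} O. Ivrii, \emph{Quasicircles of dimension $1+k^2$ do not exist}, arXiv:1511.07240.

\bibitem{IN} O. Ivrii and A. Nicolau, \emph{Analytic mappings of the unit disk which almost preserve hyperbolic area}, arXiv:2403.02798.

\bibitem{openai} OpenAI, \emph{Brennan's conjecture and sharp inverse-square integral means}, preprint, 2026, github.com/openai/math.

\bibitem{prause} I. Prause, \emph{Quasidisks and twisting of the Riemann map}, arXiv:1611.06734.

\bibitem{PS} I. Prause and S. Smirnov, \emph{Quasisymmetric distortion spectrum}, Bull. Lond. Math. Soc. \textbf{43} (2011).

\bibitem{roos} V. Roos, \emph{Variational and viscosity operators for the evolutionary Hamilton--Jacobi equation}, Commun. Contemp. Math. \textbf{21} (2019).

\end{thebibliography}
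\end{document}
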